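\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,esint}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lma}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}
\def\p{\partial}
\def\e{\epsilon}
\def\C{\mathbb C}
\def\cC{\mathcal C}
\def\cD{\mathcal D}
\def\cP{\mathcal P}
\def\cR{\mathcal R}
\def\Ric{\operatorname{Ric}}
\def\Rm{\operatorname{Rm}}
\def\BK{\operatorname{BK}}
\def\tr{\operatorname{tr}}
\def\re{\operatorname{Re}}
\def\ddb{\partial\bar\partial}
\def\K{K\"ahler }
\def\KR{K\"ahler-Ricci }

\begin{document}

\title[Existence and uniqueness of K\"ahler-Ricci flow]{On existence and uniqueness of K\"ahler-Ricci flow with nonnegative bisectional curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every complete \K metric with nonnegative bisectional curvature is the initial data of exactly one complete solution to the \KR flow, and that this solution has nonnegative bisectional curvature. Nothing is assumed about the size of the curvature or the volume of balls. The solution is immortal unless the universal cover has a compact factor. As an application, OpenAI's recent solution of Yau's uniformization conjecture is extended from positive to nonnegative bisectional curvature: the universal cover is biholomorphic to the product of a compact Hermitian symmetric space and a complex Euclidean space.
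\end{abstract}

\maketitle

\section{introduction}

Yau \cite{Y} conjectured that $\C^n$ is the only noncompact complex $n$-manifold carrying a complete \K metric of positive bisectional curvature. For nonnegative bisectional curvature, written $\BK\ge0$, he expected a vector bundle over a compact Hermitian symmetric space. Since the work of Shi \cite{Shi2}, a main approach has been the \KR flow
\begin{equation}\label{e-KR}
\p_t g_{i\bar j}=-R_{i\bar j},\qquad g(0)=g_0 .
\end{equation}
For a complete metric $g_0$ with $\BK\ge0$, a complete solution with $\BK\ge0$ has been constructed in the following cases:
\begin{enumerate}
\item[(i)] The curvature is bounded (Shi \cite{Shi1,Shi2}), or the complex sectional curvature is nonnegative (Cabezas-Rivas and Wilking \cite{CW}, Huang and Tam \cite{HT}).
\item[(ii)] Small balls have almost Euclidean volume and the sectional curvature has a quadratic lower bound (Lee and Tam \cite{LT1}). They later showed that a uniform lower bound on the volume of unit balls suffices \cite{LT2}. Under maximal volume growth this gives $M\cong\C^n$, as was first proved by Liu \cite{Liu2}.
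\item[(iii)] The bisectional curvature is strictly positive everywhere. This is part of the preprint \cite{OA} of OpenAI, which proves Yau's conjecture in that case.
\end{enumerate}
Uniqueness among all complete solutions was obtained by Huang and Peng when the initial Ricci curvature is bounded, or is suitably controlled by a reference metric \cite{HP1}. They also obtained it under lower bounds on the Ricci curvature and the injectivity radius \cite{HP2}.

We will remove all of these additional assumptions. By Ni and Tam \cite[Theorem 0.4]{NT1}, the universal cover of a complete \K manifold with $\BK\ge0$ splits isometrically and holomorphically as $N\times M'$. Here $N$ is compact, and $M'$ is a point or is noncompact and satisfies
\begin{equation}\label{e-CD}
\fint_{B(p,\rho)}\cR\le \frac{C_p}{\rho}\qquad\text{for all }\rho>0,
\end{equation}
where $\cR$ is the scalar curvature. Let $T_*$ be the maximal existence time of the flow on $N$, with $T_*=\infty$ if $N$ is a point.

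\begin{thm}\label{t-main}
Let $(M^n,g_0)$ be a complete \K manifold with $\BK\ge0$. Then \eqref{e-KR} has a smooth complete solution $g(t)$ on $M\times[0,T_*)$ with the following properties:
\begin{enumerate}
\item[(i)] $\BK(g(t))\ge0$ for all $t$.
\item[(ii)] For $p\in M$ and $T<T_*$ there is $C$ such that on $M\times(0,T]$,
$$|\Rm|(x,t)\le \frac{C\,d\log^3d}{t},\qquad d=3+d_{g_0}(p,x).$$
\item[(iii)] If $\tilde g(t)$ is any smooth complete solution of \eqref{e-KR} on $M\times[0,T]$, then $T<T_*$ and $\tilde g(t)=g(t)$.
\end{enumerate}
\end{thm}

The proof does not use \cite{OA}, where the sign of the curvature is obtained from holomorphic discs in the cotangent bundle. To our knowledge (ii) and (iii) are new even when the curvature is positive.

Lee and Tam \cite[Theorem 1.2]{LT1} proved that $\BK\ge0$ is preserved if $|\Rm|\le at^{-\theta}$ with $\theta<2$. They asked how far the curvature bound can be dropped, as it can for $U(n)$ invariant solutions \cite{YZ}. Theorem \ref{t-main} answers this question.

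\begin{cor}
Every smooth complete solution to the \KR flow with $\BK(g(0))\ge0$ has $\BK(g(t))\ge0$ for all $t$.
\end{cor}

Our application to uniformization rests on two recent preprints, whose results we quote without reproving them. Let $(X^m,g)$ be a complete noncompact \K manifold with positive bisectional curvature. Then:
\begin{enumerate}
\item[(A)] $X$ is biholomorphic to $\C^m$ (OpenAI \cite[Theorem 1.1]{OA});
\item[(B)] $\int_X\Ric^m<\infty$ (Datar, Pingali and Seshadri \cite[Theorem 1.1]{DPS}).
\end{enumerate}

\begin{thm}\label{t-unif}
Let $(M^n,g_0)$ be a complete \K manifold with $\BK\ge0$.
\begin{enumerate}
\item[(i)] The universal cover of $M$ is biholomorphic to the product of a Hermitian symmetric space $N$ of compact type (possibly a point) and a complex Euclidean space.
\item[(ii)] $M$ is a holomorphic fibre bundle over a complete flat \K manifold, with fibre $N\times\C^k$.
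\item[(iii)] If $\Ric>0$ at one point, then $M\cong N\times\C^k$. If $M$ is noncompact and $\BK>0$ at one point, then $M\cong\C^n$.
\end{enumerate}
\end{thm}

Part (i) uses (A) only. It confirms Yau's expectation for simply connected manifolds, and it removes every hypothesis on volume and sectional curvature from the simply connected case of \cite[Theorem 1.1]{LT1}. For nonnegative sectional curvature, a fibration as in (ii) with a Stein manifold in place of $\C^k$ is due to Zheng, see \cite{NT1}.

\begin{rem}
The example $\C^*$ shows that the flat base is needed. We do not prove that the structure group acts linearly on $\C^k$, and we do not claim that the rate in Theorem \ref{t-main}(ii) is optimal.
\end{rem}

We build the flow on large balls by repeated local extension, following Hochard \cite{Ho}, Simon and Topping \cite{ST2}, and Lee and Tam \cite{LT2}. In those works the curvature estimate comes from noncollapsing. Here it comes from the following observation. If $\ddb U=\Ric$ and $\p_tU=\Delta U$, then $P=\cR+|\p U|^2$ is a subsolution of the heat equation, a familiar fact (cf.\ \cite{NT2}). In addition, Cao's Harnack inequality \cite{Cao} implies that $P+U/t$ is \emph{subharmonic at each fixed time}. This gives a bound for $tP$ which is essentially linear in the oscillation of $U$, whereas the usual Bernstein estimate is quadratic. By \eqref{e-CD} the oscillation on a ball of radius $r$ is about $r$. So the radius lost in the construction is about $\sqrt{rT}$, which is much smaller than $r$.

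Section 2 contains a local Harnack inequality, and section 3 the curvature estimate. Theorem \ref{t-main} is proved in sections 4 and 5, and Theorem \ref{t-unif} in section 6.

We write $\ddb f$ for the complex Hessian, $\Delta f=\tr_g\ddb f$, $\Box=\p_t-\Delta$, $\cR=\tr_g\Ric$ and $|\p f|^2=g^{i\bar j}f_if_{\bar j}=\frac12|\nabla f|^2$. Distances and balls of $g(t)$ are denoted by $d_t$ and $B_t$. The notation $\BK\ge-\mu$ means $R(X,\bar X,Y,\bar Y)\ge-\mu|X|^2|Y|^2$. For $\mu\ge0$ it implies $|\Rm|\le C(n)\cR+C'(n)\mu$. Repeated lower indices are summed in a unitary frame. In maximum principle arguments, distance functions are replaced by smooth upper barriers without further comment.

\section{preservation of nonnegativity of bisectional curvature}

Fix $a\ge1$ and $\delta>0$, and put
$$Q(t)=\frac a{t+\delta},\qquad \ell(s,t)=\int_s^tQ^{\frac12}\le2\sqrt{a(t+\delta)}.$$
Let $g(t)$ be a continuous family of complete Riemannian metrics on a complex manifold $M$. It is required to be a smooth \KR flow only near the sets indicated. For $L,K\ge1$ define the \emph{cone}
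\begin{gather*}
\cC(x,\tau;L,K)=\{(y,t):\ 0\le t\le\tau,\ d_t(x,y)\le\varrho(t)\},\\
\varrho(t)=LQ(\tau)^{-\frac12}+K\ell(t,\tau).
\end{gather*}
It is compact. Its \emph{vertex} is $(x,\tau)$, its \emph{bottom} is the part where $t=0$, and its \emph{side} is the part where $d_t(x,y)=\varrho(t)$. On the cone let
$$\Psi(y,t)=\cosh\big(Q^{\frac12}d_t(x,y)\big)\exp\big(-Q^{\frac12}\varrho(t)\big).$$
Then $0<\Psi\le\exp(-Q^{1/2}(\varrho-d_t))\le1$. Also $\Psi\ge\frac12$ on the side, and $\Psi=e^{-L}$ at the vertex.

In this section we prove a version of the local estimate \cite[Theorem 3.2]{LT1} which includes Cao's inequality.

\begin{thm}\label{t-harnack}
For $A\ge1$ there are $K_0$ and $C$, depending only on $n$ and $A$, with the following property. Suppose that $K\ge K_0$ and that $g(t)$ is a \KR flow near $\cC(x,\tau;L,K)$. Suppose also that $\BK\ge0$ on the bottom, and that on the cone $|\Rm|\le Q$ and $|\nabla^k\Rm|\le AQ^{1+k/2}$ for $k=1,2$. Then on the cone:
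\begin{enumerate}
\item[(i)] $\BK\ge-CQ\Psi$.
\item[(ii)] For $t>0$ and every $(1,0)$ vector $V$,
$$\p_t\cR+\frac{\cR}t+2\re(V^i\cR_i)+\Ric(V,\bar V)\ge-CQ\Psi\Big(|V|^2+\frac{a(t+\delta)}{t^2}\Big).$$
\item[(iii)] Let $\eta(t)$ be closed real $(1,1)$ forms with $\p_t\eta=\ddb\tr\eta$ and $|\eta|\le AQ$. If $|\eta(0)|\le\e\le(\tau+\delta)^{-1}$, then $|\eta|\le C(\e a+Q\Psi)$.
\end{enumerate}
\end{thm}

We first recall the standard estimates for the distance, see \cite[Lemma 8.3]{P} and \cite[Section 3]{ST1}.

\begin{lma}\label{l-dist}
There is $C_0(n)\ge1$ such that the following holds. If the flow equation and $|\Rm|\le Q$ hold near a minimal geodesic from $x$ to $y$, then $\p_td_t\ge-C_0Q^{1/2}$ and $\Delta d_t\le C_0(Q^{1/2}+d_t^{-1})$ at $y$ in the barrier sense. Consequently
$$d_s(x,y)\le d_t(x,y)+C_0\ell(s,t)\qquad(s<t),$$
provided the equation and the bound hold in one of the following regions:
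\begin{enumerate}
\item[(a)] near $\bar B_{t'}(x,d_t(x,y)+C_0\ell(t',t))$ at each time $t'\in[s,t]$;
\item[(b)] on $B_s(x,\rho)\times[s,t]$ for some $\rho>d_t(x,y)+C_0\ell(s,t)$.
\end{enumerate}
\end{lma}

Suppose the equation and $|\Rm|\le Q$ hold on the cone. We have $\varrho'=-KQ^{1/2}$ and $-Q^2\le Q'<0$. The term of $\p_t\log\Psi$ which contains $(Q^{1/2})'$ is nonnegative, because $d_t\le\varrho$. So Lemma \ref{l-dist} gives
\begin{equation}\label{e-barrier}
|\nabla\mu|\le Q^{\frac12}\mu,\qquad \Box\mu\ge(K-C(n))Q\mu\qquad\text{for }\mu=\Psi\text{ and }\mu=Q\Psi.
\end{equation}

The next lemma is the algebra behind Mok's null vector condition \cite{Mok}.

\begin{lma}\label{l-mok}
Let $\alpha,\beta$ be Hermitian forms and $\gamma$ a bilinear form on $\C^n$. Suppose $\alpha(\xi,\bar\xi)+\beta(\zeta,\bar\zeta)+2\re\gamma(\xi,\zeta)\ge0$ for all $\xi,\zeta$. Then $\beta_{p\bar q}\alpha_{q\bar p}\ge\re(\gamma_{pq}\overline{\gamma_{qp}})$.
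\end{lma}

\begin{proof}
The given expression is a nonnegative Hermitian form in $(\xi,\bar\zeta)$. So it equals $\sum_m|f_m(\xi)+\overline{k_m(\zeta)}|^2$ with $f_m,k_m$ linear. Put $z_{mm'}=\langle k_m,f_{m'}\rangle$. Then $\beta_{p\bar q}\alpha_{q\bar p}=\sum|z_{mm'}|^2$ and $\gamma_{pq}\overline{\gamma_{qp}}=\sum z_{mm'}\overline{z_{m'm}}$. The Cauchy-Schwarz inequality gives the result.
\end{proof}

We regard the Harnack quantity as a curvature in space and logarithmic time, in the spirit of \cite{CC}; the same point of view appears in \cite{OA}. Let $\mathcal V=T^{1,0}M\oplus\C\p_0$. Extend the Levi-Civita connection to a connection $D$ on $\mathcal V$ by
$$D_i\p_0=-\p_i-tR_i^p\p_p,\qquad D_{\bar i}\p_0=0,$$
and let $\Delta_D=\frac12(D_iD_{\bar i}+D_{\bar i}D_i)$. Define a tensor $\Theta$, whose first two indices are in $\mathcal V$, by
\begin{gather*}
\Theta_{i\bar jk\bar l}=R_{i\bar jk\bar l},\qquad \Theta_{i\bar0k\bar l}=t\nabla_iR_{k\bar l},\qquad \Theta_{0\bar jk\bar l}=t\nabla_{\bar j}R_{k\bar l},\\
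\Theta_{0\bar0k\bar l}=tR_{k\bar l}+t^2(\p_tR_{k\bar l}+R_{k\bar p}R_{p\bar l}).
\end{gather*}

\begin{lma}\label{l-evol}
For $X\in\mathcal V$ and $Y\in T^{1,0}M$, let $X'=\Theta_{X\bar pp\bar q}e_q$ and $Y'=R_{Y\bar q}e_q$. Then
\begin{equation}\label{e-evol}
\begin{split}
\big((\p_t-\Delta_D)\Theta\big)_{X\bar XY\bar Y}={}&\Theta_{X\bar Xp\bar q}\Theta_{q\bar pY\bar Y}-\sum|\Theta_{p\bar Xq\bar Y}|^2+\sum|\Theta_{X\bar pq\bar Y}|^2\\
&-\re\big(\Theta_{X\bar X'Y\bar Y}+\Theta_{X\bar XY\bar Y'}\big).
\end{split}
\end{equation}
\end{lma}

\begin{proof}
For each $w=z^0\in\C$, the family $h=e^{-w-\bar w}g(e^{w+\bar w}t)$ is a \KR flow. Only its jets at $w=0$ will be used. View $h$ as a metric on the vertical tangent bundle of $M\times\C$, and let $I,J$ range over $0,\dots,n$. Its Chern connection is $\Gamma_{Ik}^p=h^{p\bar l}\p_Ih_{k\bar l}$, and its curvature is $\Theta_{I\bar Jk}{}^p=-\p_{\bar J}\Gamma_{Ik}^p$.

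Extend the connection to $T^{1,0}(M\times\C)$ by $D_k\p_0=\Gamma_{0k}^p\p_p$ and $D_0\p_0=D_{\bar J}\p_0=0$. It is torsion free because each slice is K\"ahler. Moreover $[D_i,D_{\bar J}]\p_I=\Theta_{I\bar Ji}{}^p\p_p$. At $w=0$ we recover the $D$ and $\Theta$ defined above.

Since $\p_th_{k\bar l}=-\Theta_{i\bar ik\bar l}$, the variation formula for the curvature and the Bianchi identity give
$$\p_t\Theta_{I\bar Jk\bar l}+\Theta_{I\bar Jk\bar p}R_{p\bar l}=D_{\bar J}D_I\Theta_{i\bar ik\bar l}=D_{\bar J}D_i\Theta_{I\bar ik\bar l}.$$
Commute the derivatives and use the Bianchi identity again. The right side becomes
$$D_iD_{\bar i}\Theta_{I\bar Jk\bar l}+\Theta_{I\bar Ji\bar p}\Theta_{p\bar ik\bar l}-\Theta_{i\bar Jq\bar i}\Theta_{I\bar qk\bar l}+\Theta_{i\bar Jk\bar p}\Theta_{I\bar ip\bar l}-\Theta_{i\bar Jq\bar l}\Theta_{I\bar ik\bar q}.$$
Now evaluate on $(X,\bar X,Y,\bar Y)$ and take real parts.
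\end{proof}

\begin{proof}[Proof of Theorem \ref{t-harnack}]
Extend $g$ to a metric $G$ on $\mathcal V$, with $\p_0\perp T^{1,0}M$ and $|\p_0|^2=a(t+\delta)=a^2/Q$. Since $tQ\le a$, we have $|\Theta|\le CQ$ in this metric. The connection $D$ differs from the product connection by a tensor of norm at most $CQ^{1/2}$, whose covariant derivative has norm at most $CQ$. Hence $H=G\otimes g$ satisfies
$$|DH|\le CQ^{\frac12},\qquad|\Delta_DH|+|\p_tH|\le CQ.$$

Let $\mu=C_1Q\Psi$ and $S=\Theta+\mu H$. Choose $C_1(n,A)$ so that $S_{X\bar XY\bar Y}>0$ on the side for all nonzero $X,Y$. The same holds on the bottom. If it fails somewhere, there is a first time $t>0$, an interior point, and unit vectors $X,Y$ with $S_{X\bar XY\bar Y}=0$. Extending $X,Y$ by radial parallel transport for $D$, we get $((\p_t-\Delta_D)S)_{X\bar XY\bar Y}\le0$ there.

The first variation in $X$ and $Y$ gives $S_{X\bar X'Y\bar Y}=S_{X\bar XY\bar Y'}=0$. So the second line of \eqref{e-evol} is at least $-CQ\mu$. Next take the second variation in a direction $(\xi,\zeta)$ with $\xi,\zeta\in T^{1,0}M$, and average it with the one in the direction $(\sqrt{-1}\xi,-\sqrt{-1}\zeta)$. This shows that Lemma \ref{l-mok} applies to
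$$\alpha_{p\bar q}=S_{p\bar qY\bar Y},\qquad\beta_{p\bar q}=S_{X\bar Xp\bar q},\qquad\gamma_{pq}=S_{p\bar Xq\bar Y}.$$
Since $\Theta_{p\bar Xq\bar Y}$ is symmetric in $p,q$ and $\mu\le C_1Q$, the first line on the right of \eqref{e-evol} is also at least $-CQ\mu$. By \eqref{e-barrier},
$$0\ge((\p_t-\Delta_D)S)_{X\bar XY\bar Y}\ge(K-C)Q\mu,$$
which is impossible for large $K$. Thus $S>0$ on the cone. Taking $X\in T^{1,0}M$ gives (i). Taking $X=t^{-1}\p_0+V$ and tracing in $Y$ gives (ii).

For (iii), let $\zeta=\e(g+t\Ric)\pm\eta$. This form is closed and $\p_t\zeta=\ddb\tr\zeta$, so it solves the Lichnerowicz heat equation
$$\Box\zeta_{i\bar j}=R_{i\bar jp\bar q}\zeta_{q\bar p}-\tfrac12(R_{i\bar p}\zeta_{p\bar j}+\zeta_{i\bar p}R_{p\bar j}).$$
Also $\zeta(0)\ge0$ and $|\zeta|\le CQ$. Let $\mu=C_2Q\Psi$, with $C_2\ge1$ chosen so that $S=\zeta+\mu g>0$ on the side. At a first unit null vector $Y$ of $S$, part (i) gives
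$$\Box\zeta_{Y\bar Y}=R_{Y\bar Yp\bar q}S_{q\bar p}\ge-CQ\mu.$$
As before this is impossible for large $K$. Hence $\zeta\ge-\mu g$, and (iii) follows because $|g+t\Ric|\le Ca$.
\end{proof}

\section{curvature estimates}

In this section $(M,g_0)$ is a complete noncompact \K manifold with $\BK\ge0$ which satisfies \eqref{e-CD}. Fix $p\in M$ and $T\ge1$. For large $r$ put
$$a=r\log^3r,\qquad\e=a^{-11}.$$
We begin with an approximate Ricci potential. The passage from the Poisson equation to the Poincar\'e-Lelong equation goes back to Mok, Siu and Yau \cite{MSY}. Part (ii) is Liu's three circle argument \cite{Liu1}.

\begin{lma}\label{l-pot}
There is a constant $C_*$ such that for all large $r$ there is a smooth function $u$ on $B_0(p,4r)$ with the following properties:
\begin{enumerate}
\item[(i)] $|\Ric(g_0)-\ddb u|\le\e$.
\item[(ii)] Let $m_y(\sigma)=\max_{\bar B_0(y,\sigma)}u$ and $\Lambda=C_*r\log r$. For $y\in B_0(p,r)$ and $0<\sigma<\sigma'\le r$,
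$$m_y(\sigma')-m_y(\sigma)\le\Lambda\log(\sigma'/\sigma).$$
\end{enumerate}
\end{lma}

\begin{proof}
All quantities in this proof refer to $g_0$, and $C$ is independent of $r$. Let $B^j=B_0(p,2^j)$, and let $u_j\in W_0^{1,2}(B^j)$ solve $\Delta u_j=\cR$. Then $u_j\le0$.

Suppose $\xi\in W^{1,2}_0(B^j)$ solves $\Delta\xi=f+\operatorname{div}X$. Since $M$ is noncompact and $\Ric\ge0$, the scale invariant Sobolev inequality \cite{SC} and Moser iteration \cite[Theorem 8.16]{GT} give
$$\sup|\xi|\le C(4^j\sup|f|+2^j\sup|X|).$$
By duality and \eqref{e-CD},
\begin{equation}\label{e-L1}
\fint_{B^j}\big(2^{-j}|u_j|+|\nabla u_j|\big)\le C2^j\fint_{B^j}\cR\le C .
\end{equation}

(i) Let $\rho=2^J$ and $\eta=\Ric-\ddb u_J$. This form is closed and trace free. So $\eta=0$ if $n=1$. If $n\ge2$, the Bochner formula and $\BK\ge0$ show that $|\eta|^2$ is subharmonic. Moreover $|\eta|^2\omega^n=-c_n\eta\wedge\eta\wedge\omega^{n-2}$, where $\omega$ is the \K form.

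Let $E(s)=\sup_{B_0(p,s)}|\eta|$ and $\rho/4\le s<s'\le\rho/2$. Let $\chi$ be a Lipschitz cutoff which is $1$ on $B_0(p,(s+s')/2)$ and is supported in $B_0(p,s')$. Replace one factor $\eta$ by $\Ric-\ddb u_J$ and integrate by parts. By \eqref{e-L1},
$$\fint_{B^J}\chi|\eta|^2\le CE(s')\fint_{B^J}(\cR+|\nabla\chi||\nabla u_J|)\le\frac{CE(s')}{s'-s}.$$
The mean value inequality \cite{LS} and volume comparison now give
$$E(s)^2\le C\Big(\frac\rho{s'-s}\Big)^{2n+1}\frac{E(s')}\rho,\quad\text{so}\quad E(s)\le\frac{E(s')}2+\frac C\rho\Big(\frac\rho{s'-s}\Big)^{2n+1}.$$
Iterating along $s_k=\rho/2-\theta^k\rho/4$, where $\frac12<\theta^{2n+1}<1$, we obtain $E(\rho/4)\le C2^{-J}$. Let $J$ be the least integer with $C2^{-J}\le\e$, and set $u=u_J$. Then (i) holds and $J\le C\log r$.

(ii) The function $h_j=u_j-u_{j+1}$ is nonnegative and harmonic on $B^j$. By \eqref{e-L1} and the Cheng-Yau estimate, $h_j\le C2^j$ and $|\nabla h_j|\le C$ on $B^{j-1}$. Let $i$ be the least integer with $2^{i-1}\ge4r$. Then
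$$-u_i(p)=-u_0(p)+\sum_{j<i}h_j(p)\le Cr.$$
Since $u=u_i-\sum_{i\le j<J}h_j$ and $u_i\le0$, we get $u\le u(p)+Cr\log r$ on $B_0(p,4r)$. Hence $m_y(2r)-m_y(r)\le Cr\log r$.

Put $f(s)=\Lambda\log s-\e s^2$ and $F=m_y-f$. For large $C_*$ we have $f'>0$ on $(0,2r]$ and $F(2r)<F(r)$. Let $d=d_0(y,\cdot)$, and let $Z$ be the unit $(1,0)$ vector in the direction of $\nabla d$. As the holomorphic sectional curvature is nonnegative,
$$\ddb f(d)(Z,\bar Z)\le\tfrac12(f''+f'/d)=-2\e,\qquad\text{while}\quad\ddb u\ge-\e g_0.$$
So $u-f(d)$ has no local maximum in $\{0<d<2r\}$. Since $u$ is subharmonic, $m_y(s)$ is attained on the sphere of radius $s$. Therefore $F(s)\le\max(F(\sigma),F(2r))$ for $\sigma\le s\le2r$. Together with $F(2r)<F(r)$, this shows that $F$ is nonincreasing on $(0,r]$, which gives (ii).
\end{proof}

The main estimate improves a given curvature bound by a factor of two.

\begin{thm}\label{t-improve}
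For $A\ge1$ there are $K,L$, depending only on $n$ and $A$, such that the following holds for all large $r$, uniformly in $0<\delta<1$. Let $2\delta\le\tau\le T+1$ and $g(0)=g_0$. Suppose the bottom of $\cC^+=\cC(x,\tau;L,K+3)$ lies in $B_0(p,r)$. Suppose that near $\cC^+$, $g(t)$ is a \KR flow and $U$ solves $\Box U=0$ with $U(0)=u$. Assume that on $\cC^+$,
$$|\Rm|+|\p U|^2\le Q,\qquad|\nabla^k\Rm|+|\nabla^{k+2}U|\le AQ^{1+\frac k2}\quad(k=0,1,2).$$
Then $|\Rm|+|\p U|^2\le Q/2$ at $(x,\tau)$.
\end{thm}

\begin{proof}
Fix $K\ge C_0$ large enough for \eqref{e-barrier} and Theorem \ref{t-harnack}. Constants $C$ depend only on $n$ and $A$. The constant $L$ is chosen in Step 4, and $r$ is chosen after $L$. Let $\varrho,\Psi$ belong to $\cC=\cC(x,\tau;L,K)$, and let $\varrho^+,\Psi^+$ belong to $\cC^+$. Put
$$\eta=\Ric-\ddb U,\qquad P=\cR+|\p U|^2,\qquad t_*=\frac\tau2,\qquad\lambda=\ell(t_*,\tau).$$
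Since $\delta\le t_*$, we have $\frac12\sqrt{at_*}\le\lambda\le\sqrt{at_*}$. Also $\varrho^+(0)\le C\sqrt{at_*}\le r/2$.

We have $\p_t\eta=\ddb\tr\eta$, so Theorem \ref{t-harnack} gives $|\eta|\le C(\e a+Q\Psi^+)$. The identities $\Box\cR=|\Ric|^2$ and $\Box|\p U|^2=-|U_{ij}|^2-|U_{i\bar j}|^2$ give
\begin{equation}\label{e-boxP}
\Box P\le|\Ric|^2-|\ddb U|^2\le CQ|\eta|.
\end{equation}
Consider the region
$$\cD=\{(y,t):\ t\le t_*,\ d_t(x,y)\le\varrho(t)+2\lambda\}.$$
There $\varrho^+-d_t\ge\lambda$. With $z=\sqrt{t_*/(t+\delta)}\ge1/\sqrt2$, it follows that
$$Q\Psi^+\le az^2e^{-az/2}/t_*\le e^{-a/4}/t_*.$$
Hence for large $r$,
\begin{equation}\label{e-deep}
\Ric\ge-\kappa g\quad\text{and}\quad|\eta|\le\kappa\quad\text{on }\cD,\qquad\kappa=a^{-9}/t_*.
\end{equation}

\medskip
\noindent\textbf{Step 1}: \emph{The oscillation of $U(\cdot,t_*)$ on $\bar B_{t_*}(x,\varrho(t_*)+\lambda)$ is at most $\Lambda'=C\Lambda\log a$.}

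The function $U-8\Psi^+$ is a strict subsolution of the heat equation. It has no maximum on the side of $\cC^+$. Indeed, moving inward from the side along a minimal geodesic, $8\Psi^+$ decreases at a rate at least $4(1-e^{-2})Q^{1/2}$, while $|\nabla U|\le\sqrt{2Q}$. So the maximum is on the bottom, and
\begin{equation}\label{e-upper}
U\le m_x(\varrho^+(0))+8\quad\text{on }\cC^+.
\end{equation}

Let $d_{t_*}(x,y)\le\varrho(t_*)+\lambda$. By Lemma \ref{l-dist}, $d_t(x,y)\le\varrho(t)+\lambda$ for all $t\le t_*$. Let $\sigma=Q(t_*)^{-1/2}\le\lambda/4$. Take a $g_0$-geodesic of length at most $\sigma$ from $y$ to a point $y'$ with $u(y')=m_y(\sigma)$. As long as this curve lies in $\cD$, its length is at most $2\sigma$ by \eqref{e-deep}. So it lies in $\cD$ for all $t\le t_*$. In $\cD$ we have $\p_tU=\cR-\tr\eta\ge-C\kappa$. Hence
$$U(y,t_*)\ge U(y',t_*)-3\ge m_y(\sigma)-4.$$
On the other hand $m_x(\varrho^+(0))\le m_y(2\varrho^+(0))$ and $\varrho^+(0)/\sigma\le Ca$. The claim follows from \eqref{e-upper} and Lemma \ref{l-pot}(ii).

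\medskip
\noindent\textbf{Step 2}: \emph{On the ball of Step 1, $\Delta(P+U/t_*)\ge-(t_*\lambda^2)^{-1}$ at time $t_*$.}

Let $V^i=g^{i\bar j}U_{\bar j}$. Since $\p_tU=\cR-\tr\eta$,
$$\p_tP=\p_t\cR+2\re(V^i\cR_i)+\Ric(V,\bar V)-2\re(V^i\p_i\tr\eta).$$
Now use $\Delta P=\p_tP-\Box P$, the estimate \eqref{e-boxP}, and Theorem \ref{t-harnack}(ii). At time $t_*$ they give
$$\Delta P+\frac{\cR}{t_*}\ge-C\big(Q^2\Psi^++Q|\eta|+Q^{\frac12}|\nabla\eta|\big).$$
Interpolating between $|\eta|\le\kappa$ and $|\nabla^2\eta|\le CQ^2$ gives $|\nabla\eta|\le C\kappa^{1/2}Q$. As $Q\le a/t_*$, the right side is at least $-Ca^{-3}t_*^{-2}$. The claim follows because $|\Delta U-\cR|\le C\kappa$ and $\lambda^2\le at_*$.

\medskip
\noindent\textbf{Step 3}: \emph{On $\bar B_{t_*}(x,\varrho(t_*))$ we have $P(\cdot,t_*)\le CQ(\tau)\Lambda'/a$.}

Let $y$ be a point of this ball. We work at time $t_*$ on $B=B_{t_*}(y,\lambda)$, where $\Ric\ge-\lambda^{-2}g$. Put
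$$v=U-\inf_BU+2,\qquad W=P+\frac v{t_*}.$$
Then $W\ge1/t_*$, so $\Delta W\ge-\lambda^{-2}W$ by Step 2. Let $B'=B_{t_*}(y,\lambda/4)$. The mean value inequality \cite{LS,SC} gives $W(y)\le C\fint_{B'}W$.

Let $\chi$ be a cutoff which is $1$ on $B'$ and is supported in $B_{t_*}(y,\lambda/2)$. Integration by parts gives
$$\int\chi^2\Big(v\Delta U+\frac12|\p U|^2\Big)\le2\int v^2|\p\chi|^2.$$
By \eqref{e-deep}, $v\Delta U\ge\cR-C\kappa v$ and $\cR\ge-n\kappa$. With volume doubling we get $\fint_{B'}P\le C\Lambda'^2/\lambda^2$. Therefore
$$P(y,t_*)\le C\Big(\frac{\Lambda'^2}{at_*}+\frac{\Lambda'}{t_*}\Big).$$
This proves the claim, since $\Lambda'/a=O(1/\log r)$ and $a/t_*\le3Q(\tau)$.

\medskip
\noindent\textbf{Step 4}: \emph{Conclusion.}

On $\cC$ we have $\Psi^+\le\Psi$, so \eqref{e-boxP} gives $\Box P\le C(\e aQ+Q^2\Psi)$. Also $P\le CQ$ on the side of $\cC$. By \eqref{e-barrier}, Step 3 and the maximum principle on $\cC\cap\{t\ge t_*\}$,
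$$P\le CQ(\tau)\frac{\Lambda'}a+CQ\Psi+C\e a\int_{t_*}^tQ.$$
At the vertex $\BK\ge-CQe^{-L}$. Hence there
$$|\Rm|+|\p U|^2\le CQ\Big(e^{-L}+\frac{\Lambda'}a\Big)+C\e a^2.$$
Choose $L$ with $Ce^{-L}\le\frac14$. Since $\Lambda'/a\to0$ and $Q\ge a/(T+2)$, the theorem follows for large $r$.
\end{proof}

\section{existence of the K\"ahler-Ricci flow}

We keep the assumptions and notation of section 3. The aim is to prove the following local result, and then to let $r\to\infty$.

\begin{thm}\label{t-local}
For all large $r$, there is a smooth solution $g_r(t)$ of \eqref{e-KR} on $B_0(p,r/2)\times[0,T]$ with
$$|\Rm|\le\frac at,\qquad\BK\ge-e^{-r},\qquad t\,\p_t(t\cR)\ge-e^{-r}.$$
\end{thm}

We need an extension lemma which does not involve the injectivity radius.

\begin{lma}\label{l-ext}
Let $\hat g$ be a complete metric on $M$ which is \K on $B(p,s+5)$, and let $\hat U$ be a smooth function on this ball. Suppose $|\nabla^k\Rm|+|\nabla^{k+1}\hat U|\le A$ there for $0\le k\le10$. Then there are $c\in(0,1)$ and $C$, depending only on $n$ and $A$, with the following property. On $B(p,s)\times[0,c]$ there are a smooth \KR flow $g(t)$ and a solution of $\Box U=0$, with initial data $\hat g$ and $\hat U$, such that $|\Rm|+|\p U|^2$ exceeds its initial value at each point by at most $Ct$.
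\end{lma}

\begin{proof}
For $x\in B(p,s+4)$, pull back by $\exp_x$ to a ball of fixed small radius in $T_xM$. There the metric and the complex structure have uniformly bounded derivatives. We measure parabolic H\"older norms in these charts, so interior Schauder estimates hold with uniform constants. By averaging a function of the distance over the exponential map, we obtain a cutoff $\chi$ with bounded derivatives which is $1$ on $B(p,s+1)$ and is supported in $B(p,s+2)$. Choose a smooth domain $\Omega$ between $B(p,s+3)$ and $B(p,s+4)$.

Let $f\in C^{\alpha,\alpha/2}$ be supported in $\operatorname{supp}\chi\times[0,c]$ and vanish at $t=0$. Let $\varphi$ solve $(\p_t-\hat\Delta)\varphi=f$ on $\Omega\times[0,c]$ with zero initial and boundary values. Then $|\varphi|\le c\sup|f|$. So the $C^{2+\alpha,1+\alpha/2}$ norm of $\varphi$ on $\operatorname{supp}\chi$ is at most $C\|f\|$. Define
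$$\Phi(f)=\chi\left(\log\frac{\det(\hat g-t\Ric(\hat g)+\ddb\varphi)}{\det\hat g}-\hat\Delta\varphi\right).$$
The expression in parentheses is $-t\cR(\hat g)$ plus a term of second order in $\ddb\varphi-t\Ric(\hat g)$. Hence for small $c$, $\|f\|$ and $\|f'\|$,
\begin{gather*}
\|\Phi(f)\|\le C(c^{\frac12}+\|f\|^2),\\
\|\Phi(f)-\Phi(f')\|\le C(c^{\frac12}+\|f\|+\|f'\|)\|f-f'\|.
\end{gather*}
So $\Phi$ has a small fixed point. Then $g=\hat g-t\Ric(\hat g)+\ddb\varphi$ is a \KR flow on $B(p,s+1)$. By interior Schauder estimates it is smooth up to $t=0$, and $\nabla^k\Rm$ is uniformly bounded on $B(p,s+\frac34)$ for $k\le2$.

Next solve $\Box U=0$ on a smooth domain between $B(p,s+\frac13)$ and $B(p,s+\frac23)$, with initial and boundary values $\hat U$. The maximum principle gives $|U-\hat U|\le Ct$. Interior estimates then bound $\nabla^kU$ on $B(p,s)$ for $1\le k\le3$. Thus the time derivatives of $\Rm$ and $|\p U|^2$ are bounded.
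\end{proof}

\begin{proof}[Proof of Theorem \ref{t-local}]
The constants $c<1$ and $K'$ below will depend only on $n$. Define
$$t_0=0,\quad t_{j+1}=t_j+\frac c{Q(t_j)},\quad q_j=Q(t_j)^{-\frac12},\quad s_j=r-K'\ell(0,t_j).$$
Then $cq_j/2\le\ell(t_j,t_{j+1})\le cq_j$. Put $s(0)=r$, and $s(t)=s_j$ for $t_{j-1}<t\le t_j$. For $0\le K''\le K'$ and $t\le t_j$ we have
\begin{equation}\label{e-stair}
s(t)\ge s_j+K''(\ell(t,t_j)-q_j).
\end{equation}
Since $a=o(r^2)$, for large $r$ we have $s_j\ge\frac9{10}r$ whenever $t_j\le T+1$ and $\delta<1$.

We prove the following statement by induction, until $t_j\ge T$.

\smallskip
\noindent$(I_j)$ \emph{There is a continuous family $g(t)$, $0\le t\le t_j$, of complete metrics with $g(0)=g_0$, and a function $U$ with $U(0)=u$, such that on
$$\cP_j=\{(y,t):\ t\le t_j,\ d_t(p,y)<s(t)\}$$
they are smooth, $g$ is a \KR flow, $\Box U=0$, and $|\Rm|+|\p U|^2\le Q$.}
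\smallskip

To start, rescale and apply Lemma \ref{l-ext}. This gives a smooth solution $(g,U)$ on $B_0(p,3r)$ for a short time. Join it to $g_0$ by a cutoff outside $B_0(p,2r)$. Choose $\delta$ so small that for $t\le3\delta$ we have $B_t(p,r)\subset B_0(p,2r)$, and that on $B_0(p,2r)$ we have $|\Rm|+|\p U|^2\le Q$ and
\begin{equation}\label{e-shi}
Q^{-1-\frac k2}|\nabla^k\Rm|+Q^{-\frac{k+1}2}|\nabla^{k+1}U|\le A\qquad(0\le k\le10)
\end{equation}
with $A=1$. Then $(I_j)$ holds for the first $j$ with $t_j\ge2\delta$.

Assume $(I_j)$ with $t_j\ge2\delta$. We claim that \eqref{e-shi} holds with $A=A(n)$ on
$$\cP_j'=\{(y,t):\ t\le t_j,\ d_t(p,y)\le s(t)-Q(t)^{-\frac12}\}.$$
For $t\le2\delta$ this is the choice of $\delta$. For $t\ge2\delta$, Lemma \ref{l-dist} shows that $\cP_j$ contains a backward parabolic cylinder of radius $c(n)Q^{-1/2}$ about $(y,t)$. The claim then follows from Shi's local estimates \cite{Shi1} and the corresponding interior estimates for the heat equation.

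Let $K,L$ be given by Theorem \ref{t-improve} for this $A$. Put $K''=K+3+C_0$ and $L_1=L+K''+2$. Let $d_{t_j}(p,x)\le s_j-L_1q_j$. By Lemma \ref{l-dist} and \eqref{e-stair}, every point $(y,t)$ of $\cC(x,t_j;L,K+3)$ satisfies
$$d_t(p,y)\le s_j-(L_1-L)q_j+K''\ell(t,t_j)\le s(t)-2q_j.$$
So this cone lies in $\cP_j'$, and Theorem \ref{t-improve} gives $|\Rm|+|\p U|^2\le Q/2$ at $(x,t_j)$.

Now apply Lemma \ref{l-ext} to $Q(t_j)g(t_j)$ and $U(t_j)$. If $c=c(n)$ is small, it extends $(g,U)$ to
$$B_{t_j}(p,s_j-(L_1+5)q_j)\times[t_j,t_{j+1}],$$
with $|\Rm|+|\p U|^2\le\frac34Q(t_j)\le Q(t)$. The equations show that the extension is smooth across $t_j$. Join the new metrics to $g(t_j)$ by a cutoff, leaving them unchanged on $B_{t_j}(p,s_j-(L_1+6)q_j)$. By Lemma \ref{l-dist}(b), this ball contains $B_t(p,s_j-(L_1+6+C_0)q_j)$ for $t_j\le t\le t_{j+1}$. So $(I_{j+1})$ holds if we take $K'=2(L_1+6+C_0)/c$. Since $t_j+\delta$ grows geometrically, we reach $T$ after finitely many steps.

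Finally let $\tau\le T$ and $d_\tau(p,x)\le3r/4$. For large $r$, the cone $\cC(x,\tau;rQ(\tau)^{1/2}/10,K)$ lies in $\cP_j'$. At its vertex, Theorem \ref{t-harnack} gives
$$\BK\ge-CQe^{-r\sqrt Q/10},\qquad t\,\p_t(t\cR)\ge-Ca^2e^{-r\sqrt Q/10}.$$
Both bounds are at least $-e^{-r}$, because $Q\ge a/(T+1)\to\infty$. The lower bound for the Ricci curvature then gives $B_0(p,r/2)\subset B_t(p,3r/4)$ for $t\le T$. This completes the proof.
\end{proof}

To compare two solutions we use $\sigma=\tr_g\tilde g+\tr_{\tilde g}g-2n$. If $\lambda_i$ are the eigenvalues of $\tilde g$ with respect to $g$, then
$$\sigma=\sum(\lambda_i+\lambda_i^{-1}-2)\ge\sum\log^2\lambda_i.$$

\begin{lma}\label{l-stab}
Let $g_0$ be any complete \K metric. Let $g,\tilde g$ be smooth solutions of \eqref{e-KR} on $B_0(p,\rho)\times[0,T]$, both with $|\Rm|\le b/t$, where $b\ge1$. If $\rho\ge C(n)\sqrt{bT}$, then $\sigma\le3\exp(-\frac\rho4\sqrt{b/T})$ on $B_t(p,\rho/4)$.
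\end{lma}

\begin{proof}
Let $Q=2b/(t+\delta)$. Choose $\delta<T$ so small that on $B_0(p,3\rho/4)$ both curvatures are at most $Q$, and $\sigma<1$ for $t\le\delta$. Modify $g(t)$ outside this ball so that it is complete. Distances and $\Box$ refer to $g(t)$.

The usual Schwarz lemma computation gives
\begin{align*}
\Box\tr_g\tilde g&\le(g^{i\bar j}-\tilde g^{i\bar j})g^{k\bar l}\tilde R_{i\bar jk\bar l},\\
\Box\tr_{\tilde g}g&\le-(g^{i\bar j}-\tilde g^{i\bar j})\tilde R_{i\bar j}{}^{k\bar l}g_{k\bar l}.
\end{align*}
In a $\tilde g$-unitary frame which diagonalizes $g$, the sum of the right sides is $\sum\tilde R_{i\bar ik\bar k}(\lambda_i-1)(\lambda_k-\lambda_k^{-1})$. So where $\sigma\le1$ we have $\Box\sigma\le CQ\sigma$, and also $|\p_t\sigma|\le CQ$. By \eqref{e-barrier} there is $K(n)$ such that
\begin{equation}\label{e-sigma}
\sigma\le3\Psi\text{ on every cone with parameter at least $K$ on which }\sigma\le1.
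\end{equation}

Let $c(n)$ be small and $K'=K+C_0+2/c$. Let $\cC$ be the cone with vertex $(p,T)$, parameter $K'$, and $\varrho(T)=\rho/2$. By Lemma \ref{l-dist} it lies over $B_0(p,3\rho/4)$. Suppose $\sigma=1$ at a first point $(y,t)$ of $\cC$, and let $t'=t-c/Q(t)>0$. The bound on $\p_t\sigma$ gives $\sigma(y,t')\ge\frac12$. But by Lemma \ref{l-dist} and the choice of $K'$, the cone $\cC(y,t';2,K)$ lies in $\cC$. So \eqref{e-sigma} gives $\sigma(y,t')\le3e^{-2}<\frac12$, a contradiction. Hence $\sigma<1$ on $\cC$, and \eqref{e-sigma} applied to $\cC$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t-main}, existence, \textup{(i)} and \textup{(ii)}]
Suppose first that $M$ is noncompact and satisfies \eqref{e-CD}. Fix $T$, and let $g_r$ be given by Theorem \ref{t-local} on $[0,2T]$, for large $r=2^k$. The lower bound for the Ricci curvature gives $B_0(p,r/16)\subset B_{g_r(t)}(p,r/8)$. By Lemma \ref{l-stab}, the metrics $g_r$ and $g_{2r}$ satisfy $\sigma\le e^{-r}$ on $B_0(p,r/16)\times[0,2T]$. Hence $g_r$ converges locally uniformly to a family $g(t)$, and
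\begin{equation}\label{e-equiv}
\tfrac12g_r(t)\le g(t)\le2g_r(t)\quad\text{on }B_0(p,r/16).
\end{equation}
\KR flows with fixed smooth initial data which are uniformly equivalent to a fixed metric have uniform interior estimates of all orders, up to $t=0$; see \cite{SW} and \cite{Shi1}. So the convergence is locally smooth. The limit solves \eqref{e-KR}, and it has $\BK\ge0$ and $\p_t(t\cR)\ge0$.

By Lemma \ref{l-dist}, the boundary of $B_0(p,r/16)$ has $g_r(t)$-distance at least $r/20$ from $p$. With \eqref{e-equiv}, this shows that $g(t)$ is complete. For $x\in B_0(p,r/16)$ and $t\le T$, \eqref{e-equiv} also gives
$$t\cR(x,t)\log2\le\int_t^{2t}\cR(x,s)\,ds=\log\frac{\det g(x,t)}{\det g(x,2t)}\le Cr\log^3r.$$
Since $\BK\ge0$, this is (ii).

In general, apply this to the factor $M'$ of the universal cover. Take the product with the flow on $N$, which preserves $\BK\ge0$ by \cite{Ba,Mok}. By Lemma \ref{l-stab} with $\rho\to\infty$, two solutions which satisfy (ii) and have the same initial data coincide. So the solutions for different $T<T_*$ fit together. For the same reason they are invariant under deck transformations, and they descend to $M$.
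\end{proof}

\section{uniqueness}

Let $g(t)$ be the solution just constructed. Let $\tilde g(t)$ be any smooth complete solution of \eqref{e-KR} on $[0,T]$. It suffices to prove $\tilde g=g$ when $T<T_*$. Indeed, if $T_*<\infty$, the curvature of $g(t)$ becomes unbounded on a compact set as $t\to T_*$. Let
$$\varphi(t)=\int_0^t\log\frac{\det g(s)}{\det g_0}\,ds.$$
Then $g(t)=g_0-t\Ric(g_0)+\ddb\varphi$ and $\p_t^2\varphi=-\cR$. Define $\tilde\varphi$ in the same way. We compare the two potentials. The use of the scalar curvature bound to produce a quadratic term in the next lemma appears in Huang and Peng \cite{HP1}.

\begin{lma}\label{l-u1}
$\varphi\le\tilde\varphi$.
\end{lma}

\begin{proof}
By the complex Hessian comparison \cite{LW}, there is $c>0$ such that $\xi=c\,d_0(p,\cdot)^2$ satisfies $\ddb\xi\le g_0$ in the barrier sense. For small $\e>0$ let $t_\e=t/(1-\e)$ and
$$v=(1-\e)\varphi(t_\e)+nt\log(1-\e)-\e\xi-\tilde\varphi(t).$$
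Then
$$\tilde g+\ddb v\ge(1-\e)g(t_\e),\qquad \p_tv=\log\frac{\det((1-\e)g(t_\e))}{\det\tilde g}.$$
The arithmetic-geometric mean inequality gives $\tilde\Delta v\ge n(e^{\p_tv/n}-1)$. Hence
\begin{equation}\label{e-quad}
\tilde\Box v\le-\frac1{2n}(\p_tv)_+^2.
\end{equation}
By Chen \cite[Corollary 2.3]{Ch}, every complete Ricci flow preserves nonnegative scalar curvature. So $\tilde\cR\ge0$. With Theorem \ref{t-main}(ii) this gives
\begin{equation}\label{e-dotv}
t\,\p_tv-v=\e\xi+\int_0^ts\,\p_s^2v\,ds\ge\e\xi-Ct(1+d_0(p,\cdot))^{\frac32}\ge-C_\e t.
\end{equation}

By \cite[Lemma 8.3]{P}, $\tilde\Box\tilde d_t(p,\cdot)\ge-C$ where $\tilde d_t\ge1$. Let $\chi$ be a smooth function with $\chi=0$ on $[0,1]$, $0\le\chi'\le1$, and $\chi'=1$ on $[2,\infty)$. For large $C'$, the function $\psi=\chi(\tilde d_t)+C't$ is proper on $M\times[0,T]$, and it satisfies $\tilde\Box\psi\ge1$ and $|\p\psi|\le1$.

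Let $b=13nT^2(\rho-\psi)^{-2}$ on $\{\psi<\rho\}$. Suppose $v-C_\e T-b$ has a positive maximum. It occurs at some $t>0$, because $v(0)\le0$. At that point $\p_tv\ge b/T$ by \eqref{e-dotv}. So \eqref{e-quad} gives
$$-\frac{b^2}{2nT^2}\ge\tilde\Box v\ge\tilde\Box b\ge-\frac{6b^2}{13nT^2},$$
which is false. Letting $\rho\to\infty$, we get $v\le C_\e T$.

Now for $\e'>0$ the strict subsolution $v-\e'\psi$ attains its maximum, necessarily at $t=0$. So $v\le\e'\psi$. Let $\e'\to0$ and then $\e\to0$.
\end{proof}

\begin{lma}\label{l-u2}
$\tilde\varphi\le\varphi$.
\end{lma}

\begin{proof}
The function $v=\tilde\varphi-\varphi$ satisfies $\p_tv\le n\log(1+\Delta v/n)$, where $\Delta$ refers to $g(t)$. Let $\rho$ be large. By Theorem \ref{t-main}(ii) and Lemma \ref{l-dist}, we have $|\Rm|\le C\rho^{3/2}/t$ on $B_t(p,\rho)$. Let
$$\psi=\sqrt{1+d_t(p,\cdot)^2}+C'\rho^{\frac34}\sqrt t,$$
with $C'$ large and independent of $\rho$. On $\{\psi<\rho\}$ we have $\p_t\psi\ge0$ and $|\p\psi|\le1$. Since $\Ric\ge0$, we also have $\Delta\psi\le C$.

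Fix $0<\e<1$ and put $\beta=\e(1-\psi/\rho)^{-2}$. Then $\Delta\beta\le C\beta^2/(\e\rho)$. At a positive maximum of $v-(t+\e)\beta$ we would have
$$\beta\le\p_tv\le n\log\Big(1+\frac{C\beta^2}{\e\rho}\Big)\le n\beta\sqrt{\frac C{\e\rho}}.$$
This is false for large $\rho$. So $v\le(t+\e)\beta$. Let $\rho\to\infty$ and then $\e\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t-main}\textup{(iii)}]
By Lemmas \ref{l-u1} and \ref{l-u2}, $\tilde\varphi=\varphi$. Hence $\tilde g=g$.
\end{proof}

\section{uniformization}

Let $g(t)$ be the solution in Theorem \ref{t-main}. The following result reduces nonnegative curvature to positive curvature, and it does not use (A) or (B). The argument is the one used by Gu \cite{Gu} for compact manifolds.

\begin{thm}\label{t-pos}
For $t>0$, every nonflat noncompact irreducible de Rham factor of the universal cover of $(M,g(t))$ has positive bisectional curvature.
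\end{thm}

\begin{proof}
Consider $f=R(X,\bar X,Y,\bar Y)\ge0$ as a function on $(T^{1,0}M\oplus T^{1,0}M)\times(0,T_*)$. In local coordinates on this space, let $-\mu\le0$ be the infimum of $\nabla^2f(\xi,\xi)$ over $|\xi|\le1$. Take the second variation in $X$ and $Y$ as in the proof of Theorem \ref{t-harnack}. It shows that Lemma \ref{l-mok} applies to
$$R_{p\bar qY\bar Y}+C\mu g_{p\bar q},\qquad R_{X\bar Xp\bar q}+C\mu g_{p\bar q},\qquad R_{p\bar Xq\bar Y}.$$
So the first line on the right of \eqref{e-evol} is locally at least $-C\mu$. The second line and $\p_tf$ are first derivatives of $f$. Thus the horizontal Laplacian of $f$ is locally at most $C(\mu+|\nabla f|)$. By the strong maximum principle of Brendle and Schoen \cite[Proposition 4]{BS}, the zero set of $f$ is invariant under horizontal paths. That is, it is invariant under parallel transport for $g(t)$.

Let $\Sigma^m$ be a factor as in the statement. It is not symmetric, since it would then be Einstein with positive Ricci curvature, and hence compact. It is not Ricci flat, since $\BK\ge0$ would then make it flat. By Berger's classification its holonomy group is $U(m)$.

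Suppose $f$ vanishes on a pair of nonzero vectors tangent to $\Sigma$. Then at every point of $\Sigma$ it vanishes on a whole $U(m)$ orbit of such pairs. The average of $f$ over such an orbit is a positive multiple of the scalar curvature of $\Sigma$. So $\Sigma$ is flat, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t-unif}]
Fix a small $t>0$. Write the de Rham decomposition of the universal cover of $(M,g(t))$ as
$$N\times\Sigma\times\C^l,\qquad\Sigma=\Sigma_1\times\dots\times\Sigma_m.$$
Here $N$ is compact, $\C^l$ is flat, and the $\Sigma_i$ are irreducible, nonflat and noncompact. By Mok \cite{Mok}, $N$ is biholomorphic to a Hermitian symmetric space of compact type. By Theorem \ref{t-pos} and (A), $\Sigma$ is biholomorphic to some $\C^k$. This proves (i).

The group of holomorphic isometries of each $\Sigma_i$ is compact. Otherwise it has an unbounded orbit, and $\Sigma_i$ contains infinitely many disjoint isometric balls. The top power of the Ricci form has the same positive integral over each of them, contrary to (B). Hence the group of holomorphic isometries of $N\times\Sigma$ is compact.

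The deck group $\Gamma$ preserves the splitting $N\times\Sigma\times\C^l$. It follows that $\Gamma$ acts properly discontinuously on $\C^l$, with finite stabilizers. Suppose a stabilizer is nontrivial, and let $\gamma$ be an element of prime order in it. Since $H^q(N,\mathcal O)=0$ for $q>0$, the holomorphic Lefschetz formula shows that $\gamma$ has a fixed point in $N$. By Smith's theorem it has a fixed point in $\Sigma\cong\C^k$. This is impossible for a deck transformation. So $\Gamma$ acts freely on $\C^l$, and $M\to\C^l/\Gamma$ is the fibre bundle in (ii).

If $\Ric(g_0)>0$ at a point, the same is true of $g(t)$ for small $t$. Then $l=0$ and $\Gamma$ is trivial, so $M\cong N\times\C^k$. If $\BK(g_0)>0$ at a point, then in addition $g(t)$ is irreducible. For noncompact $M$ this forces $N$ to be a point. This proves (iii).
\end{proof}

\end{document}
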